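\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\numberwithin{equation}{section}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\bx}{\operatorname{box}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\III}{\mathrm{III}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Cone algebras of quantum Hall states are of Type $\III_1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the cone algebras of a two-dimensional gapped ground state with a conserved charge and non-zero Hall conductance are factors of Type $\III_1$. The system may consist of spins or of fermions, and we assume neither weak interactions, nor translation invariance, nor Haag duality. It follows that every representative of a quantum Hall phase has the strongest form of large-scale entanglement. This proves, for phases with charge conservation, a conjecture of van Luijk, Stottmeister and Wilming.

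As an application of the same estimates we study the entanglement spectrum of finite regions. We find that it contains modes whose frequency is inversely proportional to their wavelength, that its variance grows at least linearly with the length of a straight piece of boundary, and that entanglement can be embezzled from the ground state with polynomially small error.
\end{abstract}

\section{Introduction}
A pure state of an infinite lattice system assigns to each region $\Lambda$ a von Neumann algebra $\mc R_\Lambda$, generated by the observables in $\Lambda$. Its type describes the entanglement between the region and the rest of the system. Type I means that the Hilbert space is a tensor product of the two parts. At the other extreme, Type $\III_1$ means that any entangled state can be \emph{embezzled}~\cite{vDH} from any vector: it can be extracted by local unitaries while the vector is changed arbitrarily little~\cite{LSWW}.

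For gapped ground states in the plane the natural regions are cones, and their type has been determined in solvable models. It is $\mathrm{II}_\infty$ for abelian quantum double models~\cite{Ogata}, while Levin--Wen models also give Type III~\cite{JNPW}. In general the type is not an invariant of the phase. Van Luijk, Stottmeister and Wilming showed that every gapped phase in two or more dimensions, even the trivial one, has representatives of Type $\III_1$. They conjectured that there are topological phases in which \emph{all} representatives are of this type~\cite{LSW}. The difficulty is that the type depends on the microscopic entanglement along the boundary of the region, which can be changed at will by local unitaries.

Here we show that quantum Hall phases have the conjectured property. More precisely, let $\omega$ be a gapped ground state of a finite range Hamiltonian on $\mb Z^2$ that conserves an on-site charge, and suppose that its Hall conductance $\sigma$ is not zero. Then $\mc R_\Lambda$ is a factor of Type $\III_1$ for every cone $\Lambda$, and more generally for every region whose boundary has arbitrarily long straight pieces. Since $\sigma$ is constant on a phase~\cite{KS}, this holds for every representative. Phases are understood here with charge conservation, as is usual for the Hall effect. We do not settle the version of the conjecture in which the symmetry may be broken.

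For free fermions a statement of this kind can be read off from the spectrum of the Fermi projection truncated to $\Lambda$, which has no gap when the Chern number is non-zero (cf.~\cite{Fidkowski}). For interacting systems Li and Haldane proposed that the entanglement spectrum resembles the spectrum of a chiral edge~\cite{LH}. This is supported by field theoretic arguments~\cite{QKL}, and by a formula that expresses $\sigma$ through the entanglement Hamiltonian~\cite{FSV}. The closest rigorous results we know of exclude special structures: $\sigma$ vanishes for commuting projector Hamiltonians~\cite{KF}, and for states with finite dimensional sites that satisfy the entanglement bootstrap axioms exactly~\cite{LLMS}. They do not determine the type.

Our proof starts from the method by which Fiedler and Naaijkens proved Haag duality for abelian quantum double models~\cite{FN}, following~\cite{Naaijkens}. They compress the algebras of a cone and of its complement to a subspace on which the ground state vector $\Omega$ is cyclic, and compare the two \emph{real} subspaces obtained by applying self-adjoint operators to $\Omega$. An excitation on the boundary can be created from either side, by deforming a ribbon. A theorem of Rieffel and van Daele~\cite{RvD75} then yields duality. We use the same two subspaces, but ask for the angle between them. In place of ribbons we take slowly varying charge fluctuations. On a length scale $R$ these can be moved from one side to the other with an error of order $R^{-1/2}$. If the algebra were not of Type $\III_1$, such operators would have to commute in expectation, up to an error of order $R^{-1}$. But their commutator is the Hall conductance. This last fact is a lattice form of the anomalous commutator in Wen's edge theory~\cite{Wen}.

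The estimates are local, and so they also apply to the reduced density matrix of a finite region. We obtain a rigorous part of the Li--Haldane picture: a boundary wave packet of length $R$ has a fixed fraction of its weight at entanglement frequencies of order $1/R$, with a first moment fixed by $\sigma$. If the boundary has a straight piece of length $L$, the entanglement energy has variance at least of order $L$, and the ground state embezzles with squared error $O(L^{-1/11})$.

The paper is organised as follows. Section~\ref{sec:setting} fixes the setting and recalls the definition of the Hall conductance. In Section~\ref{sec:real} we relate the two real subspaces to the modular operator. The main theorem is proved in Section~\ref{sec:type}, and the applications to the entanglement spectrum are in Section~\ref{sec:spectrum}. The last section discusses what remains open without symmetry.

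\section{Gapped systems with a conserved charge}\label{sec:setting}
The material in this section is standard. The treatment of charge fluctuations follows~\cite{BBDF,KS}.

We use the maximum norm $|\cdot|$ on $\mb R^2$, and write $\bx(z,r)$ for the set of sites $x\in\mb Z^2$ with $|x-z|\le r$. Each site carries either a matrix algebra (the spin case) or finitely many fermionic modes. The quasi-local algebra is $\mc A$, and $\mc A(\Lambda)$ is the subalgebra of a set $\Lambda\subset\mb Z^2$. In the spin case all operators count as even. In both cases the even part $\mc A(\Lambda)^+$ commutes with $\mc A(\Lambda^c)$, and $\mc A(\Lambda)$ is a full matrix algebra if $\Lambda$ is finite.

Let $\Pi_{z,r}$ be the trace preserving conditional expectation onto $\mc A(\bx(z,r))$. It is contractive, preserves adjoints and parity, and $\Pi_{z,r}\Pi_{z,r'}=\Pi_{z,\min(r,r')}$.

The \emph{charge} is a uniformly bounded family of self-adjoint operators $q_x\in\mc A(\{x\})$. For fermions $q_x$ is the number of particles at $x$. The Hamiltonian is the formal sum of uniformly bounded, even, self-adjoint terms $h_z\in\mc A(\bx(z,r_0))$, where $r_0\geq1$ and
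\begin{equation}\label{eq:conserve}
  \sum_x[h_z,q_x]=0\qquad\text{for all }z.
\end{equation}
It generates a time evolution $\tau_t$. Throughout, $\omega$ is a pure ground state with GNS triple $(\pi,\mc H,\Omega)$, and $H\geq0$ is the generator of $\tau_t$ on $\mc H$ with $H\Omega=0$. We assume that $\omega$ is \emph{gapped}: $\ker H=\mb C\Omega$, and $H$ has no spectrum in $(0,\gamma)$ for some $\gamma>0$. We identify $A$ with $\pi(A)$, write $\omega$ also for the vector state of $\Omega$ on $\mc B(\mc H)$, and put $\mc R_\Lambda:=\mc A(\Lambda)''$.

The letter $C$ and the symbol $O(\cdot)$ refer to constants that depend only on these data, and in particular not on a region or a position.

\subsection{Locality estimates}
We need two known results. The Lieb--Robinson bound (see~\cite{NSY}, which includes fermions) gives a constant $v$ such that
\begin{equation}\label{eq:LR}
  \|\tau_t(A)-\Pi_{z,r}\tau_t(A)\|\le C\|A\|e^{v|t|-r},\qquad A\in\mc A(\bx(z,r_0))^+.
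\end{equation}
Exponential clustering~\cite{HK,NS} gives $\mu>0$ such that for finite sets $X,Y$ and even $A\in\mc A(X)$, $B\in\mc A(Y)$,
\begin{equation}\label{eq:cluster}
  |\omega(AB)-\omega(A)\omega(B)|\le C|X||Y|\,\|A\|\|B\|\,e^{-\mu\operatorname{dist}(X,Y)}.
\end{equation}
To measure how well an operator is localised near a site $z$ we use
\[
  \|A\|_z:=\|A\|+\sup_{r\geq0}\,(1+r)^3\|A-\Pi_{z,r}A\|.
\]

\begin{lemma}\label{lem:sums}
For even $A,B\in\mc A$ and sites $z,z'$,
\begin{equation}\label{eq:decay}
  \|[A,B]\|+|\omega(AB)-\omega(A)\omega(B)|\le \frac{C\|A\|_z\|B\|_{z'}}{(1+|z-z'|)^{3}}.
\end{equation}
For a finite family of even operators $A_z$ we have
\begin{equation}\label{eq:variance}
  \Big\|\sum_z(A_z-\omega(A_z))\Omega\Big\|^2\le C\sum_z\|A_z\|_z^2.
\end{equation}
\end{lemma}
\begin{proof}
Let $r=\lfloor|z-z'|/3\rfloor$. The first claim is trivial if $r=0$. Otherwise replace $A$ and $B$ by $\Pi_{z,r}A$ and $\Pi_{z',r}B$. This changes the left hand side by at most $C\|A\|_z\|B\|_{z'}(1+r)^{-3}$. The new operators commute, and~\eqref{eq:cluster} applies to them. The second claim follows by expanding the square, because $(1+|z|)^{-3}$ is summable over $\mb Z^2$.
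\end{proof}

\subsection{Charge fluctuations and the Hall conductance}
Fix a real, odd, integrable function $W$ that decays faster than any power and satisfies $\widehat W(E):=\int W(t)e^{itE}\,dt=-i/E$ for $|E|\geq\gamma$. Such functions exist~\cite{BMNS}. Define
\[
  k_{zx}:=\int W(t)\,\tau_t\big(i[h_z,q_x]\big)\,dt.
\]

\begin{lemma}\label{lem:k}
The operators $k_{zx}$ are even and self-adjoint, and vanish if $|z-x|>r_0$. They satisfy $\omega(k_{zx})=0$, $\|k_{zx}\|\le C$ and $\|k_{zx}-\Pi_{z,r}k_{zx}\|\le C(1+r)^{-4}$. Moreover,
\begin{equation}\label{eq:k}
  \sum_xk_{zx}=0,\qquad \sum_zk_{zx}\Omega=(q_x-\omega(q_x))\Omega.
\end{equation}
\end{lemma}
\begin{proof}
The expectation vanishes because $W$ is odd. For the tail estimate, use~\eqref{eq:LR} for $|t|\le r/2v$ and the decay of $W$ for larger $|t|$. The first identity in~\eqref{eq:k} is~\eqref{eq:conserve}. The left hand side of the second is $\widehat W(H)\,iHq_x\Omega$, which by the gap is the component of $q_x\Omega$ orthogonal to $\Omega$.
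\end{proof}

Since all operators in the second identity are self-adjoint, it implies
\begin{equation}\label{eq:swap}
  \omega([q_x,A])=\sum_z\omega([k_{zx},A]),\qquad A\in\mc A.
\end{equation}

\begin{lemma}\label{lem:factor}
The algebra $\mc R_\Lambda$ is a factor for every $\Lambda\subset\mb Z^2$.
\end{lemma}
\begin{proof}
An even central element commutes with $\mc A(\Lambda)$ and with $\mc A(\Lambda^c)$, so it is a scalar by irreducibility. This settles the spin case.

For fermions, let $A$ be local and sum~\eqref{eq:swap} over $x$. The double sum converges absolutely and vanishes by~\eqref{eq:k}. Hence $\omega$ is invariant under the gauge group generated by the charge, which therefore acts continuously on the centre of $\mc R_\Lambda$. The product of two odd central elements is a scalar, so the centre has dimension at most two. A connected group acts trivially on it. As the gauge group contains the parity automorphism, every central element is even.
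\end{proof}

For a bounded real function $f$ on $\mb Z^2$ put $\kappa_z(f):=\sum_xf(x)k_{zx}$. By~\eqref{eq:k} this does not change if a constant is added to $f$. Writing $\osc_z(f)$ for the oscillation of $f$ on $\bx(z,r_0)$, we get
\begin{equation}\label{eq:kappa}
  \|\kappa_z(f)\|\le C\osc_z(f),\qquad
  \|\kappa_z(f)-\Pi_{z,r}\kappa_z(f)\|\le \frac{C\osc_z(f)}{(1+r)^{4}}.
\end{equation}
If $f$ has finite support we set
\begin{equation}\label{eq:QK}
  Q(f):=\sum_xf(x)(q_x-\omega(q_x)),\qquad K(f):=\sum_z\kappa_z(f).
\end{equation}
Then $Q(f)\Omega=K(f)\Omega$. In other words, a charge fluctuation can be created by acting only near the places where $f$ varies.

Call $f$ a \emph{ramp in direction $j$} if it depends only on $x_j$, and is constant for large positive and for large negative $x_j$. Its \emph{height} $[f]$ is the value at $+\infty$ minus the value at $-\infty$. For ramps $f$ and $g$ in directions $1$ and $2$, the sum
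\[
  \beta(f,g):=\sum_{z,z'}\omega\big([\kappa_z(f),\kappa_{z'}(g)]\big)
\]
converges absolutely by~\eqref{eq:decay}, because $z$ is confined to a vertical strip and $z'$ to a horizontal one.

\begin{definition}
Let $\chi_j$ be the indicator function of $\{x:x_j>0\}$. The \emph{Hall conductance} of $\omega$ is the real number $\sigma:=2\pi i\,\beta(\chi_1,\chi_2)$.
\end{definition}

Up to the choice of orientation this is the Hall conductance of~\cite{KS}, in units of $e^2/h$. It is shown there to be constant along gapped paths of charge conserving Hamiltonians. It is non-zero for Chern insulators such as the Haldane model~\cite{Haldane}, and for their weakly interacting versions~\cite{DS,GMP}. We will not need that it is quantised.

\begin{lemma}\label{lem:ramp}
For ramps $f,g$ in directions $1$ and $2$ we have $\beta(f,g)=[f][g]\,\sigma/2\pi i$.
\end{lemma}
\begin{proof}
The form $\beta$ is bilinear and vanishes if one argument is constant. So it is enough to show that it vanishes when one of the ramps, say $f$, is supported in a strip. Then we may expand $\kappa_z(f)$ and keep absolute convergence. Applying~\eqref{eq:swap} twice gives
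\[
  \beta(f,g)=\sum_xf(x)\sum_{z'}\omega([q_x,\kappa_{z'}(g)])
  =\sum_xf(x)\sum_{x'}g(x')\,\omega([q_x,q_{x'}])=0.\qedhere
\]
\end{proof}

\section{Real subspaces and the modular operator}\label{sec:real}
Let $\mc M\subset\mc B(\mc H)$ be a von Neumann algebra and $\varphi$ a normal state on $\mc B(\mc H)$. For bounded operators $c,d$ put
\[
  (d,c)_\varphi:=\varphi(d^*c+cd^*),\qquad \|c\|_\varphi^2:=(c,c)_\varphi.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:CS}
  |\varphi([d^*,c])|\le\|d\|_\varphi\|c\|_\varphi.
\end{equation}
Let $\mc L$ be the Hilbert space obtained from $\mc M$ and $(\cdot,\cdot)_\varphi$ by separation and completion. By~\eqref{eq:CS} there is a self-adjoint contraction $T$ on $\mc L$ with
\[
  (d,Tc)_\varphi=\varphi([d^*,c]),\qquad c,d\in\mc M.
\]
For the vector state of $\Omega$, the space $\mc L$ is the complexification of the real subspace $\overline{\mc M_{s}\Omega}$, where $\mc M_s$ is the self-adjoint part of $\mc M$. The operator $T$ records the imaginary part of the inner product on this subspace. Its relation to the modular operator goes back to Rieffel and van Daele~\cite{RvD77}. We need it for states that are not faithful, so we first compress the algebra.

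\begin{lemma}\label{lem:modular}
Let $p\in\mc M$ be the support of $\varphi\upharpoonright\mc M$, and let $\Delta$ be the modular operator of $(p\mc Mp,\varphi)$. Then $T$ is unitarily equivalent to
\[
  \frac{1-\Delta}{1+\Delta}\oplus 1\oplus(-1),
\]
where the last two summands may be absent.
\end{lemma}
\begin{proof}
The four corners $p\mc Mp$, $p^\perp\mc Mp$, $p\mc Mp^\perp$ and $p^\perp\mc Mp^\perp$ are mutually orthogonal for both forms $\varphi(d^*c)$ and $\varphi(cd^*)$. Both forms vanish on the fourth corner. On the second corner $\varphi(cd^*)=0$, so $T=1$ there, and similarly $T=-1$ on the third.

Let $\xi$ be the GNS vector of $(p\mc Mp,\varphi)$. For $c,d\in p\mc Mp$ we have $\varphi(d^*c)=\langle d\xi,c\xi\rangle$ and $\varphi(cd^*)=\langle\Delta^{1/2}d\xi,\Delta^{1/2}c\xi\rangle$. Hence $c\mapsto(1+\Delta)^{1/2}c\xi$ is isometric. Its range is dense because $p\mc Mp\,\xi$ is a core for $\Delta^{1/2}$, and it carries $T$ to $(1-\Delta)(1+\Delta)^{-1}$.
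\end{proof}

We call the spectral variable $s$ of $2\operatorname{artanh}T$ the \emph{entanglement frequency}. On the first summand it is the spectral variable of $-\log\Delta$. The next lemma says that an operator has low frequency if its action on the state can almost be cancelled from the other side. In finite dimensions it is the familiar bound of the quantum Fisher information in terms of a purification (cf.~\cite{FI}).

\begin{lemma}\label{lem:mirror}
If $c\in\mc M$ and $c'\in\mc M'$, then $\|Tc\|_\varphi\le\|c+c'\|_\varphi$.
\end{lemma}
\begin{proof}
For $d\in\mc M$ we have $(d,Tc)_\varphi=\varphi([d^*,c+c'])$. Now use~\eqref{eq:CS}.
\end{proof}

We use the following consequence of Connes' classification~\cite{Connes} (see also~\cite[Chapter XII]{Takesaki}): \emph{a factor on a separable Hilbert space that is not of Type $\III_1$ has a normal state, not necessarily faithful, such that $1$ is an isolated point of the spectrum of $\Delta$.} For a semifinite factor one takes the normalised trace on a finite projection. For Type $\III_\lambda$ with $0<\lambda<1$ one takes a periodic state. For Type $\III_0$ one takes a lacunary weight, cut down by a projection of finite weight in its centraliser.

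\begin{proposition}\label{prop:gap}
Let $\mc M$ be a factor on a separable Hilbert space $\mc H$ that is not of Type $\III_1$. Then there are a normal state $\varphi$ on $\mc B(\mc H)$ and $\delta>0$ such that
\begin{equation}\label{eq:gap}
  \delta\,|\varphi([c^*,c])|\le\|c+c'\|_\varphi^2\qquad\text{for all }c\in\mc M,\ c'\in\mc M'.
\end{equation}
\end{proposition}
\begin{proof}
Take a state as above and extend it to a normal state on $\mc B(\mc H)$. By Lemma~\ref{lem:modular} there is $\delta>0$ such that $T$ has no non-zero spectrum in $(-\delta,\delta)$. Then $\delta|T|\le T^2$, so that $\delta|(c,Tc)_\varphi|\le\|Tc\|_\varphi^2$. Lemma~\ref{lem:mirror} completes the proof.
\end{proof}

\section{The type of cone algebras}\label{sec:type}
We now construct operators that violate~\eqref{eq:gap}. After specifying the regions, we split a charge fluctuation into a part inside and a part outside, whose actions on $\Omega$ almost cancel. Then we compute the commutator of two such inner parts.

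\subsection{Regions}
All we need from a cone is a long straight piece of its boundary.

\begin{definition}
A set $\Lambda\subset\mb Z^2$ is \emph{flat at $y\in\mb R^2$ on the scale $\ell$} if there is a Euclidean unit vector $\nu$ with the following property. A site $x$ within Euclidean distance $\ell$ of $y$ belongs to $\Lambda$ if $\langle x-y,\nu\rangle>1$, and to $\Lambda^c$ if $\langle x-y,\nu\rangle<-1$. We call $\Lambda$ \emph{conelike} if for every $\ell$ it is flat at some point on the scale $\ell$.
\end{definition}

Cones with any apex, direction and opening angle in $(0,2\pi)$ are conelike, including half-planes. So are finite unions of cones with disjoint closures. We will use the following observation. If $\Lambda$ is flat at $y$ on the scale $\ell$, then it is flat on the scale $\ell/2$ at every point of the segment of length $\ell$ that is centred at $y$ and orthogonal to $\nu$.

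\subsection{Moving charge fluctuations across the boundary}
In this subsection $R\geq8r_0$ is an integer, and $\Lambda$ is flat at $y$ on the scale $20R$. Choose signs $\epsilon_j=\pm1$ with $\epsilon_j\nu_j\geq0$ and introduce the coordinates $\xi_j=\epsilon_j(x_j-y_j)/R$. Then
\begin{equation}\label{eq:normal}
  \langle x-y,\nu\rangle=R\,(|\nu_1|\xi_1+|\nu_2|\xi_2),\qquad|\nu_1|+|\nu_2|\geq1.
\end{equation}
Let $\theta(t)$ be $1$ for $|t|\le6$, zero for $|t|\geq7$, and affine in between. Define
\[
  f:=\theta(\xi_1+3)\,\theta(\xi_2-3),\qquad g:=\epsilon_1\epsilon_2\,\theta(\xi_1-3)\,\theta(\xi_2+3).
\]
Both functions are supported in $\bx(y,10R)$ and have $\osc_z\le C/R$. Each of them varies only on a square frame, of width one in the coordinates $\xi$. The two frames intersect in the squares
\[
  S_+=[3,4]^2,\qquad S_-=[-4,-3]^2.
\]
By~\eqref{eq:normal}, $S_+$ lies deep inside $\Lambda$ and $S_-$ deep inside $\Lambda^c$.

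Let $r_z$ be the largest integer $r\le R$ for which $\bx(z,r)$ lies entirely in $\Lambda$ or entirely in $\Lambda^c$. Put $\tilde\kappa_z(f):=\Pi_{z,r_z}\kappa_z(f)$, and for $X=\Lambda$ or $X=\Lambda^c$ define
\[
  K_X(f):=\sum_{z\in X}\big(\tilde\kappa_z(f)-\omega(\tilde\kappa_z(f))\big),\qquad
  a_X(f):=Q(f1_X)-K_X(f).
\]
These are self-adjoint elements of $\mc A(X\cap\bx(y,12R))^+$, of norm $O(R^2)$. The error made in the truncation is $D(f):=K(f)-K_\Lambda(f)-K_{\Lambda^c}(f)$. Since $Q(f)\Omega=K(f)\Omega$,
\begin{equation}\label{eq:cancel}
  \big(a_\Lambda(f)+a_{\Lambda^c}(f)\big)\Omega=D(f)\Omega.
\end{equation}
We make the same definitions for $g$.

\begin{lemma}\label{lem:size}
For $f$, and likewise for $g$, we have
\[
  \|K_\Lambda(f)\Omega\|^2\le C,\qquad\|D(f)\Omega\|^2\le C/R,\qquad\|a_\Lambda(f)\Omega\|^2\le CR.
\]
\end{lemma}
\begin{proof}
Only the $O(R^2)$ sites in $\bx(y,11R)$ contribute to the sums below. By~\eqref{eq:kappa} we have $\|\tilde\kappa_z(f)\|_z\le\|\kappa_z(f)\|_z\le C/R$, so the first bound follows from~\eqref{eq:variance}.

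Put $d_z=\kappa_z(f)-\tilde\kappa_z(f)$, so that $D(f)=\sum_z(d_z-\omega(d_z))$. The operator $d_z-\Pi_{z,r}d_z$ equals $d_z$ if $r\le r_z$, and equals $\kappa_z(f)-\Pi_{z,r}\kappa_z(f)$ otherwise. Hence~\eqref{eq:kappa} gives
\[
  \|d_z\|_z\le CR^{-1}(1+r_z)^{-1}.
\]
By flatness, $1+|\langle z-y,\nu\rangle|\le C(1+r_z)$. For each integer $j\geq0$ there are $O(R)$ contributing sites with $j\le|\langle z-y,\nu\rangle|<j+1$. Therefore $\sum_z\|d_z\|_z^2\le C/R$, and~\eqref{eq:variance} gives the second bound.

Finally, $Q(f1_\Lambda)\Omega=K(f1_\Lambda)\Omega$. We have $\osc_z(f1_\Lambda)\le C/R$ unless $\bx(z,r_0)$ meets both $\Lambda$ and $\Lambda^c$. This happens for $O(R)$ contributing sites, and there the oscillation is at most $2$. So $\|Q(f1_\Lambda)\Omega\|^2\le CR$ by~\eqref{eq:variance}, which proves the third bound.
\end{proof}

The two squares $S_\pm$ make opposite contributions to the commutator of $K(f)$ and $K(g)$. Restricting to $\Lambda$ keeps just one of them.

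\begin{lemma}\label{lem:crossing}
We have $\omega([K_\Lambda(f),K_\Lambda(g)])=\sigma/2\pi i+O(R^{-1})$.
\end{lemma}
\begin{proof}
Let $\zeta(t)$ be $1$ for $t\le3$, zero for $t\geq4$, and affine in between. The ramps $f_1=\zeta(\xi_1)$ and $g_1=\epsilon_1\epsilon_2\zeta(\xi_2)$ agree with $f$ and $g$ on the square $[2,5]^2$. Both have height $-\epsilon_1$, so $\beta(f_1,g_1)=\sigma/2\pi i$ by Lemma~\ref{lem:ramp}. We compare the two sums
\[
  \sum_{z,z'\in\Lambda}\omega\big([\tilde\kappa_z(f),\tilde\kappa_{z'}(g)]\big)
  \qquad\text{and}\qquad
  \sum_{z,z'}\omega\big([\kappa_z(f_1),\kappa_{z'}(g_1)]\big).
\]
In either sum there are $O(R^2)$ non-zero terms with a given difference $z-z'$. By~\eqref{eq:decay} each of them is $O(R^{-2}(1+|z-z'|)^{-3})$. Hence the terms with $|z-z'|>R/4$ contribute $O(R^{-1})$.

Consider a non-zero term of the first sum with $|z-z'|\le R/4$. Then $z$ is within distance $r_0\le R/8$ of the frame of $f$, and $z'$ is within the same distance of the frame of $g$. So both sites are within distance $3R/8$ of $S_+$, or both are within that distance of $S_-$. The second case is excluded because $z\in\Lambda$. In the same way, the non-zero terms of the second sum with $|z-z'|\le R/4$ have both sites within distance $3R/8$ of $S_+$.

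A site $z$ this close to $S_+$ lies in $\Lambda$ and has $r_z=R$, by~\eqref{eq:normal}. Moreover $\bx(z,r_0)$ is contained in the square where $f=f_1$ and $g=g_1$. By~\eqref{eq:kappa},
\[
  \|\tilde\kappa_z(f)-\kappa_z(f_1)\|+\|\tilde\kappa_z(g)-\kappa_z(g_1)\|\le CR^{-5}.
\]
There are $O(R^4)$ pairs of such sites, and all the operators have norm $O(R^{-1})$. The remaining parts of the two sums thus differ by $O(R^{-2})$.
\end{proof}

The following proposition collects everything that will be used about the lattice system.

\begin{proposition}\label{prop:modes}
Let $R\geq8r_0$ be an integer and let $\Lambda$ be flat at $y$ on the scale $20R$. Then there are $c\in\mc A(\Lambda)^+$ and $c'\in\mc A(\Lambda^c)^+$, supported in $\bx(y,12R)$ and of norm at most $CR^2$, such that
\[
  \|c\|_\omega^2\le CR,\qquad\|c+c'\|_\omega^2\le \frac CR,\qquad
  \Big|\omega([c^*,c])-\frac\sigma\pi\Big|\le \frac C{\sqrt R}.
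\]
\end{proposition}
\begin{proof}
Take $c=a_\Lambda(f)-ia_\Lambda(g)$ and $c'=a_{\Lambda^c}(f)-ia_{\Lambda^c}(g)$. The first two bounds follow from~\eqref{eq:cancel} and Lemma~\ref{lem:size}.

For the third, note that $Q(f1_{\Lambda^c})$ and $K_{\Lambda^c}(f)$ commute with $K_\Lambda(g)$. Together with $Q(f)\Omega=K(f)\Omega$ this gives
\begin{align*}
  \omega([Q(f1_\Lambda),K_\Lambda(g)])&=\omega([Q(f),K_\Lambda(g)])=\omega([K(f),K_\Lambda(g)])\\
  &=\omega([K_\Lambda(f),K_\Lambda(g)])+\omega([D(f),K_\Lambda(g)]).
\end{align*}
The last term is at most $2\|D(f)\Omega\|\|K_\Lambda(g)\Omega\|=O(R^{-1/2})$ in absolute value. The same holds with $f$ and $g$ interchanged, and $Q(f1_\Lambda)$ commutes with $Q(g1_\Lambda)$. Expanding the commutator we find
\[
  \omega([a_\Lambda(f),a_\Lambda(g)])=-\omega([K_\Lambda(f),K_\Lambda(g)])+O(R^{-1/2}).
\]
Since $[c^*,c]=-2i[a_\Lambda(f),a_\Lambda(g)]$, the claim follows from Lemma~\ref{lem:crossing}.
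\end{proof}

\subsection{The type}
We can now prove the main result. The state in Proposition~\ref{prop:gap} is not the ground state, but far from the origin the two cannot be told apart.

\begin{theorem}\label{thm:main}
Let $\omega$ be a gapped ground state of a finite range, charge conserving Hamiltonian on $\mb Z^2$, with Hall conductance $\sigma\neq0$. Then $\mc R_\Lambda$ is a factor of Type $\III_1$ for every conelike region $\Lambda$.

More generally, every factor $\mc M$ with $\mc A(\Lambda)^+\subset\mc M\subset(\mc A(\Lambda^c)^+)'$ is of Type $\III_1$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:factor} the first statement is a special case of the second. Suppose that $\mc M$ is not of Type $\III_1$, and let $\varphi$ and $\delta$ be as in Proposition~\ref{prop:gap}.

Fix $R\geq8r_0$. As $\Lambda$ is conelike, there are points $y_n\to\infty$ at which it is flat on the scale $20R$. Let $c_n\in\mc M$ and $c_n'\in\mc M'$ be the operators of Proposition~\ref{prop:modes} at these points.

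Consider any bounded sequence of even operators $X_n$ supported in $\bx(y_n,12R)$. Each $\sigma$-weak limit point of $X_n-\omega(X_n)$ commutes with all local operators, and so is a scalar. Its expectation in $\Omega$ vanishes, so the scalar is zero. Hence $\varphi(X_n)-\omega(X_n)\to0$.

We apply this to the operators on both sides of~\eqref{eq:gap}, with $c=c_n$ and $c'=c_n'$. Letting $n\to\infty$ at fixed $R$ gives
\[
  \delta\left(\frac{|\sigma|}\pi-\frac C{\sqrt R}\right)\le\frac CR.
\]
Here $\delta$ does not depend on $R$. For large $R$ this is a contradiction.
\end{proof}

By a \emph{phase} we mean a class of systems as in Section~\ref{sec:setting} that are connected by gapped paths of finite range, charge conserving Hamiltonians, after adding sites in symmetric product states if necessary.

\begin{corollary}\label{cor:phase}
In every representative of a phase with non-zero Hall conductance, the algebra $\mc R_\Lambda$ of every cone is the hyperfinite factor of Type $\III_1$. Every unit vector of $\mc H$ is an embezzling state for the pair $(\mc R_\Lambda,\mc R_\Lambda')$.
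\end{corollary}
\begin{proof}
The Hall conductance is an invariant of the phase~\cite{KS}, so Theorem~\ref{thm:main} applies. The algebra is generated by an increasing sequence of matrix algebras, and there is only one such factor of Type $\III_1$~\cite{Haagerup}. All unit vectors are embezzling for a factor and its commutant precisely when the factor is of Type $\III_1$~\cite{LSWW}.
\end{proof}

For spin systems, Haag duality identifies $\mc R_\Lambda'$ with the algebra of the complement. It holds for almost all cones whenever approximate Haag duality holds~\cite{AHD}. For the finite regions considered next it is automatic.

\section{The entanglement spectrum}\label{sec:spectrum}
In this section $\sigma\neq0$, and constants may depend on $\sigma$. We apply Section~\ref{sec:real} to $\mc M=\mc R_\Lambda$ and $\varphi=\omega$.

If $\Lambda$ is finite, then $\mc H=\mc H_\Lambda\otimes\mc K$ with $\mc R_\Lambda=\mc B(\mc H_\Lambda)\otimes1$. Let $e_i$ be an orthonormal eigenbasis of the reduced density matrix on $\mc H_\Lambda$, with eigenvalues $p_i\geq0$. The \emph{entanglement energies} are $E_i=-\log p_i$. Writing $c_{ij}=\langle e_i,ce_j\rangle$, we have $\|c\|_\omega^2=\sum_{i,j}(p_i+p_j)|c_{ij}|^2$, and $T$ multiplies $c_{ij}$ by
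\begin{equation}\label{eq:Tfinite}
  \frac{p_j-p_i}{p_i+p_j}=\tanh\frac{E_i-E_j}2.
\end{equation}
So entanglement frequencies are differences of entanglement energies.

\subsection{Soft modes}
Along the boundary of $\Lambda$, the function $f-ig$ that defines $c$ runs once around a square in the complex plane over a distance of order $R$. Thus $c$ is a charge density wave packet with wavelength of order $R$. The next result locates its entanglement frequencies. It holds for finite and for infinite regions.

\begin{theorem}\label{thm:soft}
Let $c$ be as in Proposition~\ref{prop:modes}, and let $m$ be its spectral measure for the entanglement frequency $s\in[-\infty,\infty]$. Then $m$ has total mass at most $CR$, and
\[
  \int\tanh(s/2)\,dm(s)=\frac\sigma\pi+O(R^{-1/2}).
\]
There are positive constants $C_1,C_2,C_3$ such that for all sufficiently large $R$,
\[
  m\big(\{s:\ C_1/R\le \operatorname{sgn}(\sigma)\,s\le C_2/R\}\big)\geq C_3R.
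\]
\end{theorem}
\begin{proof}
Put $t=\tanh(s/2)$. The zeroth, first and second moments of $t$ are $\|c\|_\omega^2$, $\omega([c^*,c])$ and $\|Tc\|_\omega^2$. This gives the first two claims, and $\int t^2dm\le C/R$ by Lemma~\ref{lem:mirror}.

Suppose that $\sigma>0$; otherwise replace $t$ by $-t$. Set $t_1=\sigma/(4\pi CR)$ and $t_2=4\pi C/(\sigma R)$. The sets $\{t<t_1\}$ and $\{t>t_2\}$ each contribute at most $\sigma/4\pi$ to the first moment. For large $R$ this moment is at least $3\sigma/4\pi$. Hence $\{t_1\le t\le t_2\}$ has measure at least $\sigma/(4\pi t_2)=\sigma^2R/(16\pi^2C)$. On this set $2t\le s\le3t$, once $t_2\le1/2$.
\end{proof}

\subsection{The distribution of the entanglement energy}
Let $\Lambda$ be finite, and let $E$ be the random variable that takes the value $E_i$ with probability $p_i$. We write $\mb E$ for the expectation and $\sd$ for the standard deviation. A long boundary carries many nearly independent soft modes, and together they smooth out the distribution of $E$. The following lemma makes this quantitative.

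\begin{lemma}\label{lem:parts}
Let $c_1,\dots,c_N\in\mc R_\Lambda$ and $c_1',\dots,c_N'\in\mc R_\Lambda'$ satisfy $\|c_n+c_n'\|_\omega^2\le\varepsilon$. Put
\[
  X=\frac1N\sum_nc_n^*c_n',\qquad Y=\frac1N\sum_n[c_n^*,c_n],
\]
and suppose that $\|X-\omega(X)\|_\omega\le\eta$ and $\|Y-\omega(Y)\|_\omega\le\eta$. If $G:\mb R\to\mb R$ has a bounded Lipschitz derivative $F=G'$, then
\[
  |\omega(Y)|\,|\mb E F(E)|\le3\varepsilon\big(\|F\|_\infty+\Lip F\big)+3\eta\big(\sd G(E)+\|F\|_\infty\big).
\]
\end{lemma}
\begin{proof}
Let $I=\{i:p_i>0\}$ and write $\Omega=\sum_{i\in I}\sqrt{p_i}\,e_i\otimes e_i'$. Put $G_i=G(E_i)$ for $i\in I$ and $G_i=0$ otherwise. Let $\widehat G\in\mc R_\Lambda$ be the diagonal operator with these entries, and define $F_i$ and $\widehat F$ in the same way.

First consider a single pair $c,c'$. Lemma~\ref{lem:mirror} and~\eqref{eq:Tfinite} give $\sum_{i,j}(p_i-p_j)^2(p_i+p_j)^{-1}|c_{ij}|^2\le\varepsilon$, and hence
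\begin{equation}\label{eq:small1}
  \sum_{i,j}(\sqrt{p_i}-\sqrt{p_j})^2|c_{ij}|^2\le\varepsilon.
\end{equation}
For $i,j\in I$ let $b_{ij}=\langle e_j',c'e_i'\rangle$. The component of $(c+c')\Omega$ along $e_i\otimes e_j'$ is $\sqrt{p_j}c_{ij}+\sqrt{p_i}b_{ij}$. The component of $(c+c')^*\Omega$ along $e_j\otimes e_i'$ is the complex conjugate of $\sqrt{p_i}c_{ij}+\sqrt{p_j}b_{ij}$. Adding these two expressions we obtain
\begin{equation}\label{eq:small2}
  \sum_{i,j\in I}(\sqrt{p_i}+\sqrt{p_j})^2|c_{ij}+b_{ij}|^2\le2\varepsilon.
\end{equation}
Since $\widehat G$ commutes with $c'$,
\[
  \omega([\widehat G,c^*c'])=\langle[c,\widehat G]\Omega,c'\Omega\rangle
  =\sum_{i,j\in I}\sqrt{p_ip_j}\,(G_j-G_i)\,\overline{c_{ij}}\,b_{ij}.
\]
We have $\sqrt{p_ip_j}\,|E_i-E_j|\le|p_i-p_j|$. By~\eqref{eq:small1}, \eqref{eq:small2} and the Cauchy--Schwarz inequality, replacing $b_{ij}$ by $-c_{ij}$ therefore changes the sum by at most $\sqrt2\,\varepsilon\Lip G$.

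Now average over the $N$ pairs. Put $w_{ij}=N^{-1}\sum_n|(c_n)_{ij}|^2$ and
\[
  \Phi(G):=\sum_{i,j\in I}\sqrt{p_ip_j}\,(G_i-G_j)\,w_{ij}.
\]
Subtracting the means of $\widehat G$ and $X$ and using~\eqref{eq:CS} gives $|\omega([\widehat G,X])|\le\sqrt2\,\eta\sd G(E)$. Hence
\begin{equation}\label{eq:Phi}
  |\Phi(G)|\le\sqrt2\,\big(\eta\sd G(E)+\varepsilon\Lip G\big).
\end{equation}
This only used that $G$ is Lipschitz, so it also holds for $F$.

Next, we have
\begin{equation}\label{eq:Y}
  \omega(\widehat FY)=\sum_{i,j}(p_jF_j-p_iF_i)\,w_{ij},\qquad
  |\omega(\widehat FY)-\omega(Y)\,\mb EF(E)|\le\eta\|F\|_\infty.
\end{equation}
We compare this sum with $\Phi(G)-\Phi(F)$ term by term. For $i,j\in I$ let $s=E_i-E_j$. The difference of the coefficients of $w_{ij}$, divided by $\sqrt{p_ip_j}$, equals
\[
  \big(e^{s/2}-1-\tfrac s2\big)F_j-\big(e^{-s/2}-1+\tfrac s2\big)F_i
  +\Big(\tfrac s2(F_i+F_j)-\int_{E_j}^{E_i}F(t)\,dt\Big).
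\]
The first two brackets are non-negative, with sum $2\cosh(s/2)-2$. The third is the error of the trapezoidal rule, which is at most $\frac14s^2\Lip F\le(2\cosh(s/2)-2)\Lip F$ in absolute value. Also $\sqrt{p_ip_j}\,(2\cosh(s/2)-2)=(\sqrt{p_i}-\sqrt{p_j})^2$. If $i$ or $j$ is not in $I$, then $|p_jF_j-p_iF_i|\le\|F\|_\infty(\sqrt{p_i}-\sqrt{p_j})^2$ directly. So~\eqref{eq:small1} yields
\[
  |\omega(\widehat FY)-\Phi(G)+\Phi(F)|\le\varepsilon\big(\|F\|_\infty+\Lip F\big).
\]
Combining this with~\eqref{eq:Y}, and with~\eqref{eq:Phi} for $G$ and for $F$, proves the lemma.
\end{proof}

The quantity that governs embezzlement is the probability density
\[
  P(t):=e^{-t}\,\#\{i:p_i>e^{-t}\},
\]
see~\cite{LSWW}. It is the density of the sum of $E$ and an independent exponential random variable of mean one.

\begin{theorem}\label{thm:finite}
There are constants $C$ and $L_0$ such that the following holds for every finite region $\Lambda$ that is flat at some point on a scale $L\geq L_0$.
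\begin{enumerate}[(i)]
  \item The variance of the entanglement energy is at least $L/C$.
  \item For all $s\in\mb R$,
  \[
    \int|P(t-s)-P(t)|\,dt\le C(1+|s|)\,L^{-1/11}.
  \]
\end{enumerate}
\end{theorem}
\begin{proof}
Let $R\le L/40$ be an integer, large enough for the error in the commutator in Proposition~\ref{prop:modes} to be at most $|\sigma|/2\pi$. On the flat segment choose $N\geq L/50R$ points $y_n$ with Euclidean spacing $50R$, and let $c_n,c_n'$ be the corresponding operators. Then $|\omega(Y)|\geq|\sigma|/2\pi$, and we can take $\varepsilon=C/R$ in Lemma~\ref{lem:parts}.

The summands of $X$ and $Y$ are even and have norm $O(R^4)$. Their supports contain $O(R^2)$ sites, and the $n$-th and $n'$-th supports are at distance at least $R|n-n'|$. By~\eqref{eq:cluster} we can take $\eta^2=CR^8/N\le CR^9/L$. The lemma now gives
\begin{equation}\label{eq:master}
  |\mb EF(E)|\le\frac CR\big(\|F\|_\infty+\Lip F\big)+\frac{CR^{9/2}}{L^{1/2}}\big(\sd G(E)+\|F\|_\infty\big).
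\end{equation}

For (i), take $G(t)=t$ and fix $R$ so large that the first term is at most $1/2$. Then $\sd E+1\geq L^{1/2}/C$, which proves the claim for large $L$.

For (ii), let $u$ be a real measurable function with $|u|\le1$, and put $\tilde u(t)=\int_0^\infty u(t+r)e^{-r}dr$. Then $|\tilde u|\le1$, and $\Lip\tilde u\le2$ because $\tilde u'=\tilde u-u$. Take $G(t)=\int_0^s\tilde u(t+r)\,dr$, so that $F(t)=\tilde u(t+s)-\tilde u(t)$. We have $|G|\le|s|$, $|F|\le2$, $\Lip F\le4$, and
\[
  \mb EF(E)=\int u(t)\big(P(t-s)-P(t)\big)\,dt.
\]
Apply~\eqref{eq:master} with $R=\lfloor L^{1/11}\rfloor$ and take the supremum over $u$.
\end{proof}

Part (i) shows that the entanglement spectrum of a quantum Hall state is far from flat. Part (ii) has the following operational meaning.

\begin{corollary}
Let $\Lambda$ be as in Theorem~\ref{thm:finite}, and let $\psi\in\mb C^n\otimes\mb C^n$ be a unit vector with entanglement entropy $S$. Then there are unitaries $U\in\mc R_\Lambda\otimes M_n(\mb C)$ and $U'\in\mc R_\Lambda'\otimes M_n(\mb C)$, acting on the first and second copy of $\mb C^n$ respectively, such that
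\[
  \big\|UU'(\Omega\otimes|00\rangle)-\Omega\otimes\psi\big\|^2\le C(1+S)\,L^{-1/11}.
\]
\end{corollary}
\begin{proof}
Let $p_i$ and $\tilde p_i$ be the squared Schmidt coefficients of $\Omega\otimes|00\rangle$ and $\Omega\otimes\psi$, in decreasing order. Choose $U$ and $U'$ to match the Schmidt bases. The squared distance is then
\[
  \sum_i\big(\sqrt{p_i}-\sqrt{\tilde p_i}\big)^2\le\sum_i|p_i-\tilde p_i|=\int|P(t)-\tilde P(t)|\,dt,
\]
where $\tilde P$ is defined from the $\tilde p_i$ as $P$ is from the $p_i$. If $\lambda_k$ are the non-zero squared Schmidt coefficients of $\psi$, then $\tilde P(t)=\sum_k\lambda_kP(t+\log\lambda_k)$. The claim follows from Theorem~\ref{thm:finite}(ii), since $\sum_k\lambda_k|\log\lambda_k|=S$.
\end{proof}

For fermions, neither this corollary nor Corollary~\ref{cor:phase} asserts that the unitaries can be chosen even.

\section{The case of phases without symmetry}
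Our results concern representatives that conserve an on-site charge. This enters in Proposition~\ref{prop:modes}, where $Q(f)$ is split exactly into an operator in $\Lambda$ and one in $\Lambda^c$. After conjugation by a circuit that breaks the symmetry there is still a conserved charge, but it is no longer on-site, and the splitting fails. The Hall conductance alone cannot be expected to help in that situation. For example, the bosonic integer quantum Hall state is believed to lie in the trivial phase once the symmetry is forgotten, and that phase contains states of Type I.

It is natural to expect that without symmetry a non-zero chiral central charge forces Type $\III_1$. We have not proved this. Proposition~\ref{prop:gap} does not refer to a symmetry, so it would be enough to find operators that behave like those of Proposition~\ref{prop:modes}. The obvious candidates are smeared densities of the entanglement Hamiltonian itself. To use them one needs to control the locality of the modular flow along the boundary, which the argument given here avoids.

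Finally, the exponent $1/11$ in Theorem~\ref{thm:finite} comes from estimating the fluctuations of $X$ and $Y$ by operator norms, and we do not expect it to be optimal. A Gaussian distribution of entanglement energies with variance of order $L$ would give the exponent $1/2$.

\end{document}
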